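\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage{times}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\P}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\slnq}{\mathrm{SL}(n,\Q)}
\newcommand{\slnz}{\mathrm{SL}(n,\Z)}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\sz}{\mathrm{sz}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\Ent}{\mathsf{H}}
\newcommand{\Inf}{\mathsf{I}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ph}{\varphi}

\begin{document}

\title[Invariable generation]{Invariable generation of
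$\slnz$ and $\slnq$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that $\slnz$, all arithmetic subgroups of $\slnq$, and
$\slnq$ itself are invariably generated for every $n\geq 3$. This
answers questions of Kantor, Lubotzky, and Shalev. The proof finds a
principal congruence subgroup in any Zariski dense subgroup of
$\slnq$ that contains a transvection and $n-1$ elements with suitably
placed non-real eigenvalues. In particular, a Zariski dense subgroup
of $\slnq$ containing a transvection is either discrete in
$\SL(n,\R)$ or contains a principal congruence subgroup.
\end{abstract}

\maketitle

A group $G$ is \emph{invariably generated} if no proper subgroup
meets all conjugacy classes of $G$. Equivalently, each transitive
action of $G$ on more than one point has an element without fixed
points. Finite groups have this property, by a theorem of Jordan. So
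do virtually solvable groups, whereas non-abelian free groups do not
\cite{Wiegold}. Kantor, Lubotzky, and Shalev showed that in a linear
group, finitely many classes can exclude all proper subgroups only if
the group is virtually solvable. They asked whether $\slnz$ for
$n\geq 3$, and $\slnq$, are invariably generated
\cite[Section~5, Problems~6 and 7]{KLS}.

Results for related groups have been negative. Non-elementary
convergence groups are not invariably generated \cite{Gelander}, and
neither are certain higher rank arithmetic groups with the congruence
subgroup property \cite{GM}. The case of $\SL(3,\Z)$ is left open in
\cite[Question~1.6]{GM}. Dey and Hurtado \cite{DH} found that a
Zariski dense subgroup of $\SL(3,\Z)$ acts minimally on flags as soon
as it has an element of infinite order with a non-real eigenvalue.
They also showed that minimality alone does not force finite index.

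We answer both questions affirmatively for all $n\geq 3$
(Theorems~\ref{Arithmetic} and \ref{Rational}). Our strategy comes
from the algorithms of Detinko, Flannery, and Hulpke \cite{DFH}: find
enough transvections in a subgroup $H$ to obtain a principal
congruence subgroup (PCS), and then finish in a congruence quotient.
In \cite{DFH} the transvections are available because $H$ is known to
have finite index. Here we must produce them from elements that are
given only up to conjugacy. Theorem~\ref{Main} does this. It states
that a Zariski dense group $H\leq\slnq$ contains a PCS if it contains
a transvection and, for each $1\leq i<n$, an element that rotates its
$i$th and $(i+1)$st eigendirections through an irrational angle.

What is needed is one exact coincidence in $H$, namely two
transvections with the same center and different axes. We obtain it
by counting. Suppose that the $H$-orbit of the center of a
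transvection has about $T^\delta$ points of height at most $T$. At
negligible cost in height, these points can be moved so that they
spread along projective lines with nearly full dimension. Most points
of a line are moved by very many elements of $H$ with little increase
in length. If the coincidence never occurs, then the resulting points
are essentially distinct, and there are too many of them for the
exponent $\delta$.

Section~\ref{Background} fixes notation and derives a PCS from the
coincidence. In Section~\ref{Flags} we approximate flags at a
polynomial rate. Section~\ref{Orbit} spreads the orbit along lines,
and Section~\ref{Branching} multiplies its points. The main results
are assembled in Section~\ref{Results}. The hypothesis $n\geq 3$ is
essential to the method, which says nothing about $\SL(2,\Q)$.

\section{Transvections and rotations in $\slnq$: background}
\label{Background}

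\subsection{Preliminaries}

Throughout, $n\geq 3$, $V=\R^n$, and $\Gamma_n=\slnz$. The PCS
$\Gamma_{n,m}$ is the kernel on $\Gamma_n$ of reduction modulo
$m\geq 1$. Vectors are columns and covectors are rows. A
\emph{transvection} is a matrix $1+v\ph$ where $v\neq 0$, $\ph\neq 0$,
and $\ph v=0$. Its \emph{center} is $\R v$ and its \emph{axis} is
$\ker\ph$. We write $t_{ij}(m)$ for the elementary transvection with
$m$ in position $(i,j)$, and $E_{n,m}$ for the group generated by the
$t_{ij}(m)$.

A non-zero vector and the point of $\P=\P(V)$ that it spans are
denoted by the same letter. Flags are complete. Distances between
points, subspaces, or flags refer to $\mathrm{O}(n)$-invariant
Riemannian metrics, and subspaces are represented by unit Pl\"ucker
vectors. The notation $X\lesssim Y$ means $X=O(Y)$, and $X\asymp Y$
means $X\lesssim Y\lesssim X$.

The \emph{height} $\hgt(x)$ of a rational point $x\in\P$ is the length
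of a primitive integer vector spanning it. Distinct rational points
$x$, $y$ are at distance $\gtrsim 1/(\hgt(x)\hgt(y))$. For
$h\in\slnq$ put $\sz(h)=d\|h\|$, where $d$ is the least common
denominator of the entries of $h$. Then $\sz$ is submultiplicative,
$\sz(h^{-1})\leq\sz(h)^{n-1}$, and $\hgt(hx)\leq\sz(h)\hgt(x)$.

For each $L\geq 1$ we partition $\P$ into the Voronoi cells of a
maximal $1/L$-separated set, and let $[x]_L$ be the cell of $x$. Cells
have diameter at most $2/L$, and a ball of radius $O(1/L)$ meets
$O(1)$ of them. Shannon entropy and mutual information are denoted
$\Ent$ and $\Inf$.

\subsection{Constructing a PCS from two transvections}

\begin{proposition}\label{Elementary}
$\Gamma_{n,m^2}\leq E_{n,m}$.
\end{proposition}
\begin{proof}
See \cite[Proposition~1.12]{DFH}; cf.~\cite{Tits}.
\end{proof}

The next lemma is a special case of a theorem of Venkataramana
\cite{Venka}. It has a short proof from
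Proposition~\ref{Elementary}.

\begin{lemma}\label{TwoTransvections}
If a Zariski dense group $H\leq\slnq$ contains two transvections with
the same center and different axes, then $H$ contains a PCS.
\end{lemma}
\begin{proof}
Let $v\in\Q^n$ span the center. Let $\Psi$ be the set of rational
covectors $\psi$ such that $\psi v=0$ and $1+mv\psi\in H$ for some
integer $m\neq 0$. This is a $\Q$-space of dimension $k\geq 2$. By
density there is $h\in H$ such that
$\dim(\Psi\cap\Psi h^{-1})=\max(0,2k-n)$ and $\psi'h^{-1}v\neq 0$ for
some $\psi'\in\Psi$. Take $\psi\in\Psi$ with $\psi hv=0$. For suitable
non-zero $m$, $m'$, the group $H$ contains $t=1+mv\psi$ and
$t'=1+m'hv\psi'h^{-1}$, and so it contains
\[
t'tt'^{-1}t^{-1}=1+mm'(\psi'h^{-1}v)\,hv\psi .
\]
Thus $\psi\in\Psi h^{-1}$. It follows that $\max(0,2k-n)\geq k-1$,
whence $k=n-1$.

Now choose an integer matrix $g$ whose columns are independent and
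are multiples of vectors in $Hv$. Each $gt_{ij}(1)g^{-1}$ has a
non-trivial power in $H$, so $gE_{n,m}g^{-1}\leq H$ for some $m$. By
Proposition~\ref{Elementary},
$\Gamma_{n,m^2|\det g|}\leq g\Gamma_{n,m^2}g^{-1}\leq H$.
\end{proof}

\subsection{Rotations}

Let $1\leq i<n$. We call $g\in\SL(n,\R)$ an \emph{$i$-rotation} if its
eigenvalues satisfy
\[
|\lambda_1|>\cdots>|\lambda_i|=|\lambda_{i+1}|>\cdots>|\lambda_n|,
\]
and no positive power of $\lambda_i$ is real. Then
$\lambda_{i+1}=\overline{\lambda_i}$. Conjugates and positive powers
of $g$ are $i$-rotations, and $g^{-1}$ is an $(n-i)$-rotation.

\begin{lemma}\label{RotationsExist}
$\Gamma_n$ contains an $i$-rotation for each $i$.
\end{lemma}
\begin{proof}
The companion matrix of $\mathrm{x}^3-\mathrm{x}-1$ has eigenvalues
$\lambda>1$, $\mu$, $\overline{\mu}$. If $\mu^k$ were real then it
would have two equal conjugates in a cubic field, so would be
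rational and equal to $\lambda^k$. This is impossible for $k\geq 1$,
since $|\mu|<1$. Form the block sum of a high power of this matrix,
$\lfloor (n-3)/2\rfloor$ hyperbolic elements of $\SL(2,\Z)$ with
distinct positive traces, and a block $(1)$ if $n$ is even. We may
arrange for any number of the hyperbolic blocks to have an eigenvalue
smaller in modulus than the non-real pair. This covers all $i>n/2$,
and inversion covers $i<n/2$. For $i=n/2$, use $(n-4)/2$ hyperbolic
blocks and the companion matrix of the Salem polynomial
$\mathrm{x}^4-\mathrm{x}^3-\mathrm{x}^2-\mathrm{x}+1$.
\end{proof}

\section{Approximation of flags}\label{Flags}

In this section $H\leq\slnq$ is Zariski dense and contains an
$i$-rotation for each $i$. Always $0<\eps\leq 1/2$. Let $z_j(F)$ be
the Pl\"ucker vector of the $j$-dimensional member of a flag $F$.

\begin{lemma}\label{GeneralPosition}
For each flag $F_0$ there is a finite set $\Phi\subseteq H$ with the
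following property. Given linear maps $\chi_j$ on $\Lambda^jV$,
$1\leq j<n$, some $h\in\Phi$ satisfies
$|\chi_jz_j(hF_0)|\gtrsim\|\chi_j\|$ for all $j$.
\end{lemma}
\begin{proof}
We may assume that the $\chi_j$ are unit covectors. The flag variety
is irreducible and $HF_0$ is Zariski dense in it, so some $h\in H$
makes all $\chi_jz_j(hF_0)$ non-zero. The same $h$ serves for nearby
tuples of covectors. Now use compactness.
\end{proof}

An \emph{$i$-circle} is the set of flags that agree with a given flag
in all dimensions other than $i$. An $i$-rotation $g$ has an
attracting $i$-circle $\mathcal{C}(g)$, whose $j$-dimensional member
for $j\neq i$ is the invariant subspace belonging to
$\lambda_1,\ldots,\lambda_j$. The proof below is a covering argument
of the kind used for blenders \cite{BD}.

\begin{lemma}\label{Circle}
Let $g\in H$ be an $i$-rotation and $F_0$ be a flag. There is $C$ such
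that, for all $F\in\mathcal{C}(g)$ and all $\eps$, some $h\in H$ with
$\sz(h)\leq\eps^{-C}$ moves $F_0$ to within $\eps$ of $F$.
\end{lemma}
\begin{proof}
Let $p_j$ be the spectral projection of $\Lambda^jV$ for the
eigenvalues of $g$ of largest modulus. It has rank $1$ if $j\neq i$.
The image of $p_i$ is a plane $\Pi$, which contains $z_i(F)$ for all
$F\in\mathcal{C}(g)$. Choose an inner product on $\Lambda^iV$ in which
$p_i$ is orthogonal and $g$ acts on $\Pi$ as a multiple of a rotation
$R$. This rotation has infinite order. After rescaling, $g^k$ differs
from $p_j$ on $\Lambda^jV$ for $j\neq i$, and from $R^kp_i$ on
$\Lambda^iV$, by an error exponentially small in $k$.

By density there is $g'\in H$ such that $M=p_ig'|_\Pi$ has singular
values $b_1>b_2>0$. Fix a small $\eta>0$. Take a finite set $S$ of
elements $g^kg'g^{k'}$, with $k$ and $k'$ so large that after
rescaling each acts on $\Lambda^iV$ within $\eta$ of $R^kMR^{k'}p_i$.
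We also require the $R^k$ that occur to be $\eta$-dense among
rotations. Then the rescaled operators have two properties.
\begin{itemize}
\item[(a)] For each covector $\zeta$ there is $s\in S$ with
$|\zeta s|\leq(b_2+O(\eta))|\zeta|$.
\item[(b)] Each $s\in S$ preserves the cones of angle $45^\circ$ about
$\Pi$ and about $\Lambda^2\Pi$. In the second cone, it multiplies the
length of the $\Lambda^2\Pi$-component by at least $b_1b_2-O(\eta)$.
\end{itemize}
By (b), every product $w$ of $t$ elements of $S$ has
$\|p_iw\|^2\gtrsim(b_1b_2-O(\eta))^t$. Since $b_2^2<b_1b_2$, for small
$\eta$ repeated use of (a) gives $\kappa<1$ with the following
property. For each unit covector $\zeta$ and each $t$, some such
product satisfies $|\zeta w|\lesssim\kappa^t\|p_iw\|$.

Let $k=C_1t$, where $C_1$ is a large integer. Take $\zeta=\zeta p_i$
vanishing on $R^{-k}z_i(F)$, and the corresponding $w$. By
Lemma~\ref{GeneralPosition} there is $h_0\in\Phi$ such that the
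vectors $z_j=z_j(h_0F_0)$ satisfy $|p_jwz_j|\gtrsim\|p_jw\|$ for all
$j$. So the direction of $p_iwz_i$ is within $O(\kappa^t)$ of
$R^{-k}z_i(F)$. Also $|p_jwz_j|\geq e^{-O(t)}|wz_j|$, with a constant
independent of $C_1$. Hence, if $C_1$ is large enough, $g^kwh_0F_0$ is
within $O(\kappa^t)$ of $F$. As $\sz(g^kwh_0)\leq e^{O(t)}$, we may
take $t\asymp\log(1/\eps)$.
\end{proof}

\begin{proposition}\label{Density}
For each flag $F_0$, the conclusion of Lemma~{\rm\ref{Circle}} holds
for all flags $F$, with a constant independent of $F$.
\end{proposition}
\begin{proof}
Fix $i$-rotations $g_i\in H$ and flags $F_i\in\mathcal{C}(g_i)$. Call
$F$ \emph{reachable with constant $C$} if the conclusion holds for
each of the starting flags $F_0,F_1,\ldots,F_{n-1}$. All points of the
$\mathcal{C}(g_i)$ are reachable with a common constant.

Suppose that $F$ is reachable with constant $C$, and that $F'$ is on
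the $i$-circle through $F$. Take $h$ with $\sz(h)\leq\eps^{-C}$ and
$hF_i$ within $\eps$ of $F$. Then $F'$ is within $O(\eps)$ of $hF''$
for some $F''\in\mathcal{C}(g_i)$. Since $h$ is
$\eps^{-O(C)}$-Lipschitz, approximating $F''$ to within $\eps^{O(C)}$
and applying $h$ shows that $F'$ is reachable, with a constant
depending only on $C$. By the Bruhat decomposition, every flag is
obtained from $F_1$ by at most $n(n-1)/2$ moves along circles.
\end{proof}

\begin{corollary}\label{Contraction}
There is an integer $C_0\geq 1$ such that, for all $\eps$ and all
orthonormal bases $(e_j)$ of $V$ and $(f_j)$ of $V^*$, some $h\in H$
with $\sz(h)\leq\eps^{-C_0}$ satisfies
\[
\Lambda^jh=\rho_j\big((e_1\wedge\cdots\wedge e_j)
(f_1\wedge\cdots\wedge f_j)+O(\eps)\big),\qquad 1\leq j<n,
\]
for certain non-zero real numbers $\rho_j$.
\end{corollary}
\begin{proof}
Being Zariski dense, $H$ contains an element $g$ whose eigenvalues
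have distinct moduli \cite{Prasad}. Use Proposition~\ref{Density} to
find $h_1$ moving the attracting flag of $g$ to within $\eps$ of the
flag of spans $\langle e_1,\ldots,e_j\rangle$. Likewise let $h_2$ move
the repelling flag of $g$ to within $\eps$ of the flag of subspaces
$\ker f_1\cap\cdots\cap\ker f_j$. The rescaled operators
$\Lambda^jg^t$ converge exponentially to projections of rank $1$. So
$h=h_1g^th_2^{-1}$ is as required when $t$ is a large multiple of
$\log(1/\eps)$, rounded up.
\end{proof}

We call such an $h$ an \emph{$\eps$-contraction from $(f_j)$ to
$(e_j)$}.

\section{The orbit of the center of a transvection}\label{Orbit}

In this section and the next, $H$ is as in Section~\ref{Flags} and
contains a transvection $u=1+v\ph$. Replacing $u$ by a power, we
assume that $v$ and $\ph$ are integral. Let $\cO\subseteq\P$ be the
$H$-orbit of $v$, and put
\[
\cN(T)=|\{x\in\cO:\hgt(x)\leq T\}|,\qquad
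\delta=\limsup_{T\to\infty}\frac{\log\cN(T)}{\log T}.
\]
Clearly $\delta\leq n$. If $x\in\cO$ and $\ph x\neq 0$, then the
points $u^mx=x+m(\ph x)v$ show that $\delta\geq 1$.

Let $f_1$ be a coordinate covector, and let $K$ be the set of vectors
$x$ with $f_1x=1$ and all coordinates in $[-1,1]$. We view $K$ both as
an $(n-1)$-dimensional cube and as a subset of $\P$. The $n$ choices
of $K$ cover $\P$. The letter $\pi$ stands for a unit covector
orthogonal to $f_1$. Given a large parameter $r$, a \emph{$\pi$-slab
of width $\Delta$} is a set $\{x\in K:|\chi x|\leq\Delta\}$, where
$\chi$ is a unit covector within $1/r$ of the plane
$\langle f_1,\pi\rangle$.

\subsection{Folding}

We construct piecewise projective maps that expand strongly in a
chosen direction while hardly changing heights.

Choose $c\in H$ such that $a=\ph cv$ and $b=\ph c^{-1}v$ are non-zero,
and $\ph c^{-1}$, $\ph$, $\ph c$ are linearly independent. Define
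$Bx=c(x-a^{-1}(\ph cx)v)$. The kernel of $B$ is $\R v$, so $B$
restricts to an automorphism of the non-zero space
$E=\ker\ph\cap\ker\ph c^{-1}$. Since $\ph c$ does not vanish on $E$,
there is a unit vector $e\in E$ with $\ph cB^je\neq 0$ for all
$j\geq 0$.

Fix $k\geq 1$ and let $r$ be large in terms of $k$. In this subsection
implied constants may depend on $k$, but not on $r$ or $\pi$. Choose
orthonormal bases with $f_1$ as above, $f_2=\pi$, and
\[
e_1=e+O(1/r),\qquad |\ph e_1|\asymp 1/r,\qquad |\ph e_2|\asymp 1 .
\]
Let $h$ be an $r^{-2}$-contraction from $(f_j)$ to $(e_j)$.

\vspace*{10pt}

${\tt Fold}(x)$

\vspace*{1mm}

Input: $x\in K$.

Output: an element $\omega_x$ of $H$.

\begin{enumerate}
\item $x_0:=\rho_1^{-1}hx$.
\item For $j=1,\ldots,k$, let $m_j$ be the integer such that
$x_j:=cu^{m_j}x_{j-1}$ satisfies
$1\leq\ph x_j/(a\,\ph x_{j-1})<2$.
\item Return $\omega_x:=wh$, where $w:=cu^{m_k}\cdots cu^{m_1}$.
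\end{enumerate}

\vspace*{10pt}

We have $x_0=e_1+O(r^{-2})$ and
$\ph x_j=\ph cx_{j-1}+m_ja\,\ph x_{j-1}$. So step (2) is well defined,
and by induction
\begin{equation}\label{FoldEstimates}
x_j=B^je+O(1/r),\qquad |\ph x_j|\asymp 1/r,\qquad |m_j|\asymp r .
\end{equation}

\begin{proposition}\label{Fold}
Put $x'=\omega_xx\in\P$. There is an integer $C$, independent of $k$,
$r$, $\pi$, such that the following hold. Here $X\subseteq K$ and
$X'=\{x':x\in X\}$.
\begin{itemize}
\item[{\rm (i)}] $\hgt(x')\leq r^C\hgt(x)$ if $x$ is rational.
\item[{\rm (ii)}] If $X$ or $X'$ has diameter at most $r^{1-k}$, then
$\omega_x$ takes at most $r^C$ values on $X$.
\item[{\rm (iii)}] If $\omega_x$ is constant on $X$, and $X'$ has
diameter at most $2\Delta$, then $X$ lies in a $\pi$-slab of width
$r^{C-k}\Delta$.
\item[{\rm (iv)}] If $\omega_x$ is constant on $X$, and $X$ has
diameter at most $\Delta$, then $X'$ lies within $r\Delta$ of a
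projective line.
\end{itemize}
\end{proposition}
\begin{proof}
(i) The denominators of $w$ are bounded and $|x_k|\asymp|x_0|$. Hence
$\hgt(x')\lesssim\sz(h)\hgt(x)$.

(ii) Suppose that $X$ has diameter at most $r^{1-k}$. Once
$m_1,\ldots,m_{j-1}$ are given, $x_{j-1}$ is confined to a set of
diameter $O(r^{j-k})$. Now
\[
m_j=-\ph cx_{j-1}/(a\,\ph x_{j-1})+O(1),
\]
and by \eqref{FoldEstimates} this quotient varies by $O(r^{j+2-k})$.
So there are $O(1)$ choices of $m_j$ for $j\leq k-2$, and $O(r^2)$
words $w$ in all.

For $X'$ we run the argument backwards. The vectors $y_j=c^{-1}x_j$
satisfy $y_{j-1}=c^{-1}u^{-m_j}y_j$. Also $|\ph y_j|\asymp 1/r$ for
$j\geq 1$, and $\ph y_0=O(1/r)$. Therefore
$m_j=\ph c^{-1}y_j/(b\,\ph y_j)+O(1)$. This quotient is unchanged by
rescaling, so the same count applies to $m_k,\ldots,m_1$ in turn.

(iii) If $\chi=\mu(\ph+O(1/r))$ and $|m|\asymp r$, then
$\chi cu^m=\chi c+m(\chi cv)\ph$ has the same form, with $|\mu|$
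multiplied by a factor $\asymp r$. So for any $\chi=\ph+O(1/r)$,
\begin{equation}\label{Covectors}
|\chi w|\asymp r^k,\qquad
\ph\wedge\chi w=\mu\,(\ph\wedge\ph c+O(1/r))
\end{equation}
for some $\mu\neq 0$. By \eqref{FoldEstimates} we can choose such a
$\chi$ that vanishes at one point of $X'$. Then
$|\chi x_k|\lesssim\Delta$ throughout $X$. The unit covector
$\widehat\chi=\chi wh/|\chi wh|$ thus satisfies
\[
|\widehat\chi x|\lesssim\|h\|\,\|h^{-1}\|\,r^{-k}\Delta,\qquad x\in X.
\]
Next, $|(\ph\wedge\ph c)(e_1\wedge e_2)|\asymp 1$, because
$\ph e_1=O(1/r)$ while $|\ph e_2|\asymp|\ph ce_1|\asymp 1$. By
\eqref{Covectors} and Corollary~\ref{Contraction}, $\ph h\wedge\chi wh$
is proportional to $f_1\wedge f_2+O(r^{-2})$. Hence $\widehat\chi$ is
within $1/r$ of $\langle f_1,\pi\rangle$.

(iv) Since $u-1$ has rank $1$, we have $\|\Lambda^2u^m\|\lesssim|m|$
for $m\neq 0$, and so $\|\Lambda^2w\|\lesssim r^k$. Also
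$\|w\|\gtrsim r^k$ by \eqref{Covectors}. So the second singular value
of $w$ is $O(1)$. The vectors $x_0$ lie in a set of diameter
$O(\Delta)$. Hence the $x_k$ lie within $O(\Delta)$ of a plane
containing one of them and the leading singular direction in the
image of $w$.
\end{proof}

\subsection{Profiles}

A \emph{critical family} consists of finite sets $X_T\subseteq\cO$,
indexed by an unbounded set of numbers $T$, such that
$|X_T|\geq T^{\delta-o(1)}$ and all heights in $X_T$ are at most
$T^{1+o(1)}$. Critical families exist, and necessarily
$|X_T|=T^{\delta+o(1)}$.

For $x\in K$ and $\sigma\geq 0$, let $Q_\sigma(x)$ be the dyadic cube
of side $2^{-\lceil\sigma\log_2T\rceil}$ containing $x$. A critical
family is \emph{regular with profile $f$} if $X_T\subseteq K$ and
\[
|X_T\cap Q_\sigma(x)|=T^{\delta-f(\sigma)+o(1)}
\]
uniformly for $x\in X_T$ and $0\leq\sigma\leq 2$. The following
reduction is standard; cf.~\cite{Bourgain}.

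\begin{lemma}\label{Regular}
After passing to subsets and a subsequence, any critical family
becomes a regular one. The profile is non-decreasing and Lipschitz,
with $f(0)=0$ and $f(2)=\delta$.
\end{lemma}
\begin{proof}
Some $K$ contains a proportion at least $1/n$ of $X_T$. Put
$J=\lfloor\sqrt{\log T}\rfloor$, and treat the values $\sigma=2j/J$
for $j=J,\ldots,0$ in turn. At each stage sort the cubes $Q_\sigma$ by
the dyadic range of the number of remaining points that they contain,
and keep only the class with the most points. The total loss is a
factor $(\log T)^{O(J)}=T^{o(1)}$. Later stages remove whole cubes of
earlier stages. So in the end, at each of these scales, all occupied
cubes have the same population up to a factor $2$. A cube at one scale
contains $O(T^{2(n-1)/J})$ cubes of the next. Hence the
Arzel\`a--Ascoli theorem gives a Lipschitz profile along a
subsequence. Finally $f(2)=\delta$, because the points of $X_T$ are
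$T^{-2-o(1)}$-separated.
\end{proof}

The next lemma combines Marstrand's averaging over directions with
the method of local entropy averages \cite{HS}. Its point is that the
direction of a slab needs to be known only to within $T^{-\theta}$.

\begin{lemma}\label{Projection}
Let $(X_T)$ be regular with profile $f$, and let $x$ be uniformly
distributed on $X_T$. Fix $\theta>0$ and integer multiples
$0\leq\sigma_0<\sigma_1\leq 2$ of $\theta$, and put $r=T^\theta$. For
each $T$ there is $\pi$ with the following property. If $Z$ is a
function of $x$, each of whose values confines $x$ to a $\pi$-slab of
width $T^{-\sigma_1}$, then
\[
\Ent(Z\mid Q_{\sigma_0})\geq
\Big(\int_{\sigma_0}^{\sigma_1}\min(1,f')-o(1)\Big)\log T .
\]
\end{lemma}
\begin{proof}
Let $\sigma$ run over $\sigma_0,\sigma_0+\theta,\ldots,\sigma_1-\theta$.
Partition $\R$ into intervals of length $T^{-\sigma-\theta}$, and let
$Y_\sigma$ be the interval containing the value of $\pi$ at the center
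of $Q_{\sigma+\theta}(x)$.

The covector of a non-empty thin $\pi$-slab has the form
$\alpha f_1+\beta\pi+O(1/r)$ with $|\beta|\gtrsim 1$. So $\pi$ varies
by $O(T^{-\sigma-\theta})$ on the intersection of such a slab of width
$T^{-\sigma_1}$ with a cube $Q_\sigma$. Thus
$\Ent(Y_\sigma\mid Q_\sigma,Z)=O(1)$. By the chain rule,
\begin{equation}\label{Chain}
\Ent(Z\mid Q_{\sigma_0})\geq
\sum_\sigma\Inf(Z;Q_{\sigma+\theta}\mid Q_\sigma)\geq
\sum_\sigma\big(\Ent(Y_\sigma\mid Q_\sigma)-O(1)\big).
\end{equation}

Now $\Ent(Y_\sigma\mid Q_\sigma)$ is the mean of $-\log P_\pi(x)$,
where $P_\pi(x)$ is the proportion of points in $X_T\cap Q_\sigma(x)$
with the same $Y_\sigma$ as $x$. Choose $\pi$ uniformly at random. A
point at distance $\asymp T^{-\tau}$ from $x$ has the same $Y_\sigma$
with probability $O(T^{\tau-\sigma-\theta})$. Summing over dyadic
distances, we see that the average of $P_\pi(x)$ over $\pi$ is at most
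\[
\max_{\sigma\leq\tau\leq\sigma+\theta}
T^{-(f(\tau)-f(\sigma))-(\sigma+\theta-\tau)+o(1)} .
\]
For each $\tau$ in this range,
\[
f(\tau)-f(\sigma)+(\sigma+\theta-\tau)\geq
\int_\sigma^{\sigma+\theta}\min(1,f').
\]
By Jensen's inequality, the last sum in \eqref{Chain} has the required
size on average over $\pi$. That sum does not involve $Z$, so one
$\pi$ serves for all $Z$.
\end{proof}

\subsection{Concentration along lines}

We fold twice. The first folding moves entropy from fine scales to
coarse ones; a related idea appears in \cite{BH24}.

\begin{lemma}\label{Slope}
Some regular critical family has a profile with
$\operatorname{ess\,sup}f'\geq 1$.
\end{lemma}
\begin{proof}
Take any regular critical family. If its profile is not as required
then $\min(1,f')=f'$ almost everywhere. Let $k$ be large,
$\theta=1/k$, and $r=T^\theta$. Choose $\pi$ by Lemma~\ref{Projection}
for $\sigma_0=0$ and $\sigma_1=2-C\theta$, and apply ${\tt Fold}$. By
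Proposition~\ref{Fold}~(iii), the lemma applies to
$Z=(\omega_x,[x']_T)$. So $\Ent(Z)\geq(\delta-O(\theta))\log T$ for
large $T$. By (ii), $\Ent(\omega_x\mid[x']_T)\leq C\theta\log T$.
Hence the points $x'$ occupy at least $T^{\delta-O(\theta)}$ cells. By
(i), their heights are at most $T^{1+O(\theta)}$.

Keep one point in each occupied cell, and let $k$ tend to infinity
slowly with $T$. This gives a critical family with $O(1)$ points in
any cube of side $1/T$. A regular subfamily has a profile with
$f(1)=\delta\geq 1$, and we are done.
\end{proof}

\begin{proposition}\label{Lines}
For each $\eps>0$ there is $\gamma>0$ such that the following holds
for every $\eta>0$ and arbitrarily large $T$, with $L=T^\gamma$. There
is a random pair $(x,\ell)$, taking finitely many values, where
$x\in\cO$ and $\ell$ is a projective line, such that
\begin{itemize}
\item[{\rm (i)}] $\hgt(x)\leq T^{1+\eta}$, and each value of $x$ has
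probability at most $T^{\eta-\delta}$;
\item[{\rm (ii)}] $x$ is within $L^{-2}$ of $\ell$;
\item[{\rm (iii)}] $\Ent([x]_L\mid\ell)\geq(1-\eps)\log L$.
\end{itemize}
\end{proposition}
\begin{proof}
Take the family of Lemma~\ref{Slope}. By the Lebesgue density theorem
there are rationals $\gamma>0$ and $\sigma_0\geq 3\gamma$ such that
$\sigma_0+\gamma\leq 2$ and
\[
\int_{\sigma_0}^{\sigma_0+\gamma}\min(1,f')\geq(1-\eps/2)\gamma .
\]
Let $\theta$ be small, with $k=\sigma_0/\theta$ and $\gamma/\theta$
integers, and put $r=T^\theta$. Choose $\pi$ by
Lemma~\ref{Projection} for $\sigma_1=\sigma_0+\gamma-C\theta$, and
apply ${\tt Fold}$ to a uniformly random $x\in X_T$. Let $\ell$ be the
line given by Proposition~\ref{Fold}~(iv) for the points with
prescribed $Q_{\sigma_0}(x)$ and $\omega_x$. We claim that $(x',\ell)$
is the required pair.

By Proposition~\ref{Fold}~(ii), the map $x\mapsto x'$ is at most
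$r^C$-to-one. So (i) and (ii) hold when $\theta$ is small. The
variable $Z=(\omega_x,[x']_L)$ confines $x$ to a $\pi$-slab of width
$T^{-\sigma_1}$. Hence
\begin{align*}
\Ent([x']_L\mid\ell)&\geq
\Ent(Z\mid Q_{\sigma_0})-\Ent(\omega_x\mid Q_{\sigma_0})\\
&\geq\big((1-\eps/2)\gamma-2C\theta-o(1)\big)\log T,
\end{align*}
which gives (iii).
\end{proof}

\section{Branching}\label{Branching}

We now show that most points of a projective line are moved by many
elements of $H$ with little increase in length. The symbols $c$, $B$,
$e$ are redefined in this section.

\subsection{A free semigroup}

Let $u'=1+v'\ph'$ be a power of an $H$-conjugate of $u$, with $v'$,
$\ph'$ integral and $\ph v'\neq 0\neq\ph'v$. Put
$W=\ker\ph\cap\ker\ph'$. Then $V=W\oplus\langle v,v'\rangle$; let
$\pr$ be the projection onto $W$. The group $\langle u,u'\rangle$
fixes $W$ pointwise. We identify $g\in\langle u,u'\rangle$ with the
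matrix $(g_{ij})\in\SL(2,\Z)$ by which it acts on the coordinates
$(\ph x,\ph'x)^\top$. Thus $\ph g=g_{11}\ph+g_{12}\ph'$. With
$q=|(\ph v')(\ph'v)|$, the group contains
\[
U^+=\begin{pmatrix}1&q\\0&1\end{pmatrix},\qquad
U^-=\begin{pmatrix}1&0\\q&1\end{pmatrix},
\]
and these generate a free semigroup.

By density we may choose $c\in H$ such that $\ph'cv\neq 0$,
$\ph c^{-1}v'\neq 0$, and neither $\ph'c$ nor
\[
D(x)=(\ph cx)(\ph'cv)-(\ph'cx)(\ph cv)
\]
vanishes identically on $W$. Define
\[
Bx=\pr\,c\Big(x-\frac{\ph'cx}{\ph'cv}\,v\Big).
\]
If $x\in W$ and $Bx=0$, then the vector in parentheses lies in
$\R c^{-1}v'\cap\ker\ph=0$, so that $x=0$. Hence $B$ restricts to an
automorphism of $W$. Fix a unit vector $e\in W$ with $\ph'cB^je\neq 0$
and $D(B^je)\neq 0$ for all $j\geq 0$.

For small $\eps>0$ put $g_*=U^-(U^+)^{\lceil 1/\eps\rceil}$. The next
lemma is a form of Beardon's result that a non-elementary Fuchsian
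group with a parabolic element has exponent greater than $1/2$
\cite{Beardon}.

\begin{lemma}\label{Letters}
There is $\nu>0$ such that, for all small $\eps$ and all $A_0$ large
in terms of $\eps$, there exist $A\in[A_0^{1/2},A_0]$ and
$\cK\subseteq\langle u,u'\rangle$ with $|\cK|\geq A^{1+\nu}$ and the
following properties. Implied constants depend on $\eps$.
\begin{itemize}
\item[{\rm (i)}] Each $g\in\cK$ has positive entries $g_{ij}\asymp A$,
and $g_{11}\leq\eps g_{12}$.
\item[{\rm (ii)}] $|\ph c^{-1}g^{-1}v|\asymp\|g\|$ for
$g\in\cK\cup\{g_*\}$.
\item[{\rm (iii)}] The covectors $\ph g$, $g\in\cK$, are pairwise
non-proportional; so are the $\ph c^{-1}g^{-1}$.
\end{itemize}
\end{lemma}
\begin{proof}
Give the letter $U^+(U^-)^j$ the weight $4q^2j$, which bounds the norm
of its matrix. As the harmonic series diverges, there are $j_0$ and
$\nu>0$ with $\sum_{j\leq j_0}(4q^2j)^{-1-2\nu}=1$. Extend weights
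multiplicatively to words in these $j_0$ letters. The words whose
weight exceeds $A_0$, but none of whose proper prefixes has this
property, form a complete prefix code. So the $(-1-2\nu)$th powers of
their weights sum to $1$. They therefore give at least $A_0^{1+2\nu}$
distinct matrices of norm $O(A_0)$. For some $A\leq A_0$, a proportion
$\gtrsim 1/\log A_0$ of these have norm $\asymp A$. Since $\SL(2,\Z)$
has $O(A^2)$ elements of norm $O(A)$, we get $A\geq A_0^{1/2}$.
Multiplying the matrices on both sides by $g_*$ gives (i).

On $\langle v,v'\rangle$ we have $\ph c^{-1}=\alpha_1\ph+\alpha_2\ph'$,
where $\alpha_1\neq 0$. Then
$\ph c^{-1}g^{-1}v=(\alpha_2g_{11}-\alpha_1g_{12})\ph'v$, which gives
(ii). Only $O(1)$ matrices in $\SL(2,\Z)$ of norm $O(A)$ send a fixed
primitive row to a given row of length $\asymp A$. So (iii) holds
after $|\cK|$ is reduced by a constant factor.
\end{proof}

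\subsection{Segments and paths}

With $C_0$ as in Corollary~\ref{Contraction}, fix integers
\begin{equation}\label{Parameters}
p\geq 3/\nu,\qquad J_0=3nC_0,\qquad
J_1>(2p+1)(3C_0+1)(n+1)/\nu,
\end{equation}
and put $J=J_0+J_1$. Next fix $\eps$ small in terms of $J$. Let $A$
and $\cK$ be as in Lemma~\ref{Letters} with $A$ large, and put
$G=A^{2p+1}$. Implied constants may depend on $J$ and $\eps$, except
that the constant in a term $O(\eps)$ does not depend on $\eps$.

A \emph{segment of depth $j$} is a map $\xi(s)=w+sx$,
$s\in[1/2,1]$, where
\[
\ph w=1,\qquad |w|\lesssim 1,\qquad \ph x=0,\qquad
x=tG\,(B^je+O(\eps))\ \text{ for some } t\asymp 1 .
\]
The constants in this definition are fixed successively for
$j=0,\ldots,J$.

Let $\xi$ have depth $j<J$, let $g\in\cK\cup\{g_*\}$, and put
$y=\ph gc$. Then $y=g_{12}(\ph'c+O(\eps))$, so $|yv|\asymp\|g\|$ and
$|yx|\asymp\|g\|G$. Set $\Lambda=1$ if $g\in\cK$, and $\Lambda=|yv|$
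if $g=g_*$. For $m\in\Z$ define
\begin{gather*}
\lambda(s)=yu^m\xi(s)=yw+m\,yv+s\,yx,\\
I(g,m)=\{s\in[1/2,1]:\Lambda\leq\lambda(s)<2\Lambda\}.
\end{gather*}
Note that the intervals $I(g_*,m)$, $m\in\Z$, partition $[1/2,1]$.

\begin{lemma}\label{Step}
If $I(g,m)$ is non-empty then $|m|\asymp G$, and there is a segment
$\xi'$ of depth $j+1$ such that
\[
gcu^m\xi(s)=\lambda(s)\,\xi'(s'),\qquad s'=\Lambda/\lambda(s),
\]
for all $s\in I(g,m)$. On this interval $|ds'/ds|\asymp\|g\|G$.
\end{lemma}
\begin{proof}
Let $s_*$ be the zero of $\lambda$. It is within $O(1/G)$ of
$[1/2,1]$, and $m=-s_*\,yx/yv+O(1)$. Hence $|m|\asymp G$. Put
$\zeta=w+s_*x+mv$. Since $u^mx=x$, the displayed identity holds for
$\xi'(s')=w'+s'x'$, where
\[
w'=gcx/yx,\qquad x'=gc\zeta/\Lambda .
\]
Plainly $\ph w'=1$, $|w'|\lesssim 1$, and $\ph x'=y\zeta/\Lambda=0$.
From $\ph gc\zeta=0$ and $\det g=1$ we get
$\ph'gc\zeta=-\ph c\zeta/g_{12}$. As $g_{12}\geq 1/\eps$, it follows
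that $gc\zeta=\pr\,c\zeta+O(\eps)|\zeta|$. Finally,
\[
\zeta=s_*tG\Big(B^je-\frac{\ph'cB^je}{\ph'cv}\,v+O(\eps)\Big),
\]
so that $x'=(s_*t/\Lambda)G\,(B^{j+1}e+O(\eps))$.
\end{proof}

A \emph{path} from the point $\xi(s)$ is a sequence
$(g_1,m_1),\ldots,(g_i,m_i)$ obtained by iterating this lemma. That
is, $s\in I(g_1,m_1)$, the new parameter $s'$ lies in the interval
$I(g_2,m_2)$ belonging to $\xi'$, and so on. The word
$\omega=g_icu^{m_i}\cdots g_1cu^{m_1}$ of a path has bounded
denominators, and
\begin{equation}\label{PathBounds}
|\omega\xi(s)|\asymp|\xi(s)|,\qquad \|\omega\|\lesssim(AG)^i .
\end{equation}

The following second moment estimate rests on a bound of the kind
known for greatest common divisor sums \cite{Gal}.

\begin{lemma}\label{Cover}
Let $\xi$ have depth less than $J$. Every $s\in[1/2,1]$ outside a set
of measure $O(A^{-\nu/2})$ lies in $\gtrsim|\cK|/A$ of the intervals
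$I(g,m)$ with $g\in\cK$.
\end{lemma}
\begin{proof}
For $g\in\cK$ and $y=\ph gc$ put $\vartheta_g=yx/yv$. These numbers
all have the same sign, and $|\vartheta_g|\asymp G$. If
$\tilde g\neq g$ then, by Lemma~\ref{Letters}~(iii),
\[
|\vartheta_g-\vartheta_{\tilde g}|\asymp
A^{-2}\,|g_{11}\tilde g_{12}-g_{12}\tilde g_{11}|\,|D(x)|
\gtrsim G/A^2 .
\]
So the $\vartheta_g$ are more than $2$ apart. The number $s$ lies in
some $I(g,m)$ precisely when $\vartheta_gs$ lies in a certain arc of
$\R/\Z$, of length $1/|yv|\asymp 1/A$.

The indicator function of an arc of length $l$ has a trigonometric
minorant of degree at most $d$, with mean $l-1/(d+1)$ and all Fourier
coefficients at most $l+1/(d+1)$ in modulus
\cite[Chapter~1, \S2]{Montgomery}. Take $d\asymp A$ with $d\geq 2|yv|$
for all $g$. Let $S(s)$ be the sum over $g$ of these minorants
evaluated at $\vartheta_gs$, and let $\mu\asymp|\cK|/A$ be the sum of
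their means. Majorize the indicator function of $[1/2,1]$ by a
non-negative integrable function whose Fourier transform is supported
in $[-1,1]$. This gives
\[
\int_{1/2}^1|S-\mu|^2\lesssim A^{-2}\sum_{g,\tilde g}M_{g\tilde g}
\leq A^{-2}|\cK|\,\|M\|,
\]
where the symmetric matrix $M$ is defined by
\[
M_{g\tilde g}=|\{(i,i')\in\{1,\ldots,d\}^2:
|i\vartheta_g-i'\vartheta_{\tilde g}|\leq 1\}| .
\]

The trace of $M^{2p}$ counts closed walks of length $2p$ in $\cK$ with
steps labeled by such pairs. A walk is determined by its start and its
labels. The product of the ratios $i/i'$ around a closed walk is
$1+O(1/G)$. As $d^{2p}=o(G)$, this product is exactly $1$. By the
divisor bound there are $O(d^{2p+1})$ sequences of labels with this
property. Since $|\cK|\lesssim A^2$, we obtain
\[
\|M\|^{2p}\leq\operatorname{tr}M^{2p}\lesssim A^{2p+3},
\]
and so $\|M\|\lesssim A^{1+\nu/2}$. By Chebyshev's inequality,
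$S\geq\mu/2$ outside a set of measure
$O(A^{1+\nu/2}/|\cK|)=O(A^{-\nu/2})$.
\end{proof}

A path from a segment of depth $0$ is \emph{complete} if it consists
of $J_0$ steps with $g_*$ followed by $J_1$ steps with elements of
$\cK$.

\begin{lemma}\label{Paths}
Let $\xi$ have depth $0$, and let $I\subseteq[1/2,1]$ be an interval
of length at least $G^{-J_0}$. For all $s\in I$ outside a set of
measure $O(A^{-\nu/2}|I|)$, there are $\gtrsim A^{\nu J_1}$ complete
paths from $\xi(s)$.
\end{lemma}
\begin{proof}
We first show, by induction on $i\leq J_1$, that on any segment of
depth $J-i$ all parameters outside a set of measure $O(A^{-\nu/2})$
start $\gtrsim(|\cK|/A)^i$ paths of length $i$ with letters in $\cK$.
This is trivial for $i=0$. For the inductive step, note that there are
$O(|\cK|G)$ non-empty intervals $I(g,m)$. In each, the parameters $s$
for which $s'$ is exceptional have measure $O(A^{-\nu/2}/(AG))$, by
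Lemma~\ref{Step}. So the number of intervals in which a given $s$ has
this defect has integral $O(A^{-\nu/2}|\cK|/A)$. By Markov's
inequality and Lemma~\ref{Cover}, all $s$ outside a set of measure
$O(A^{-\nu/2})$ lie in $\gtrsim|\cK|/A$ intervals without defect. This
completes the induction.

Now prefix $i\leq J_0$ steps with $g_*$. We claim that on a segment of
depth $J_0-i$, the exceptional parameters in any interval $I$ have
measure $O(A^{-\nu/2}(|I|+G^{-i}))$. The case $i=0$ has just been
proved. In general $I$ meets $O(G|I|+1)$ of the intervals $I(g_*,m)$,
and on each of them $|ds'/ds|\asymp G$. So the claim for $i-1$ bounds
the measure by a constant times $A^{-\nu/2}(|I|+(G|I|+1)G^{-i})$, as
required. Take $i=J_0$.
\end{proof}

\subsection{Counting the new points}

Suppose that the stabilizer in $H$ of the point $v$ preserves
$\ker\ph$. Then each $x=hv\in\cO$ has a well-defined \emph{axis}
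$x^*=h\ker\ph$, and $(hx)^*=hx^*$ for all $h\in H$. The axis will
record the path by which a point was reached.

\begin{proposition}\label{Gain}
Under this supposition there is $\eps_0>0$ such that the following
holds for all large $L$ and all $T$, $N\geq 1$. Let $(x,\ell)$ be a
random pair, taking finitely many values, with $x\in\cO$ of height at
most $T$ and $\ell$ a projective line within $L^{-2}$ of $x$. Suppose
that each value of $x$ has probability at most $1/N$, and that
$\Ent([x]_L\mid\ell)\geq(1-\eps_0)\log L$. Then
\[
\cN(RT)\geq NR^{n+1}\quad\text{for some }R\geq L^{\eps_0}.
\]
\end{proposition}
\begin{proof}
Apply Lemma~\ref{Letters} with $A_0=L^{1/((2p+2)J)}$. Then
$(AG)^J\leq L$ and $\log A\asymp\log L$.

\emph{Moving the lines into position.} Say that $(x,\ell)$ is
\emph{transverse} to an orthonormal basis $(f_j)$ if the values of
$f_1$, $f_1\wedge f_2$, $f_1\wedge\cdots\wedge f_{n-1}$ on $x$,
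$\ell$, $x^*$ respectively are at least $\kappa$ in modulus. By
averaging over all bases, for a suitable $\kappa=\kappa(n)>0$ there is
a basis to which $(x,\ell)$ is transverse with probability at least
$1/2$. Fix such a basis.

Fix $w_0$ with $\ph w_0=1$. As $v\notin\langle w_0,e\rangle$, there is
a hyperplane $\Pi_0$ containing $w_0$ and $e$ but not $v$. Choose an
orthonormal basis $(e_j)$ with $e_1$ proportional to
$w_0+\frac34Ge$, with
$\langle e_1,e_2\rangle=\langle w_0,e\rangle$, and with
$\langle e_1,\ldots,e_{n-1}\rangle=\Pi_0$. Let $h$ be a
$G^{-3}$-contraction from $(f_j)$ to $(e_j)$.

If $(x,\ell)$ is transverse, then $hx^*$ is within $O(G^{-3})$ of
$\Pi_0$, and $h\ell$ is within $O(G^{-3})$ of $\langle w_0,e\rangle$.
So $h\ell$ carries a segment of depth $0$, namely
$w_0+O(G^{-3})+sG(e+O(G^{-3}))$. The arc
$\ell^+=\{z\in\ell:|f_1z|\geq\kappa|z|/2\}$ has length $\asymp 1$, and
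$h$ maps it to an interval of parameters $s=3/4+O(G^{-2})$. Along
$\ell^+$, the derivative of $s$ with respect to arc length has modulus
$\asymp G|\rho_2|/\rho_1^2$, and
\[
|\rho_2|/\rho_1^2\gtrsim\|h\|^{-n}\geq G^{-J_0}.
\]
Thus Lemma~\ref{Paths} applies. For all $z\in\ell^+$ outside a set of
length $O(A^{-\nu/2})$, there are $\gtrsim A^{\nu J_1}$ complete paths
from $hz$. Call these points $z$ \emph{good}.

\emph{Many points of $\cO$ are near good points.} Let $P$ be the
probability that $(x,\ell)$ is transverse but $x$ is not within $2/L$
of a good point of $\ell^+$. In that event, the point of $\ell$
nearest to $x$ is the center of an arc of $\ell^+$ of length $2/L$
with no good points. So, given $\ell$, this event confines $[x]_L$ to
$O(A^{-\nu/2}L)$ cells. In any case $[x]_L$ is confined to $O(L)$
cells. Therefore
\[
\Ent([x]_L\mid\ell)\leq\log L-\tfrac12P\nu\log A+O(1).
\]
If $\eps_0$ is small then $P\leq 1/4$. Hence at least $N/4$ values of
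$x$ belong to a transverse pair and are within $2/L$ of a good point
$z$. For each such $x$ choose one such $\ell$ and $z$. By
\eqref{PathBounds} and $(AG)^J\leq L$, the word $\omega$ of any
complete path from $hz$ satisfies $|\omega hx|\lesssim\|h\|\,|x|$. So
\begin{equation}\label{NewHeight}
\hgt(\omega hx)\lesssim\sz(h)\,T\leq G^{3C_0}T .
\end{equation}
We have produced $\gtrsim NA^{\nu J_1}$ pairs consisting of a point
$x$ and a path.

\emph{Each point $\omega hx$ arises $O(1)$ times.} Let the path be
$(g_1,m_1),\ldots,(g_J,m_J)$. Take a covector $\psi_0$ with kernel
$hx^*$, and put
\[
\psi_j=\psi_{j-1}u^{-m_j}c^{-1}g_j^{-1}.
\]
Then $\ker\psi_J=(\omega hx)^*$ is determined by the point
$\omega hx$. We claim that $|\psi_jv|\asymp|\psi_j|$ for all $j$. This
holds for $j=0$ because $v\notin\Pi_0$. If it holds for $j-1$, then
\[
\psi_{j-1}u^{-m_j}=\psi_{j-1}-m_j(\psi_{j-1}v)\ph
\]
is proportional to $\ph+O(1/G)$. By Lemma~\ref{Letters}~(ii), the
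direction of $\psi_j$ is within $O(1/G)$ of that of
$\ph c^{-1}g_j^{-1}$, and the claim follows for $j$.

The directions $\ph c^{-1}g^{-1}$, $g\in\cK$, are distinct and
rational of height $O(A)$. So they are $\gtrsim A^{-2}$ apart, which
is much more than $1/G$. Hence the direction of $\psi_j$ determines
$g_j$, and with it the direction of $\psi_{j-1}u^{-m_j}$. Only $O(1)$
integers $m_j$ are then compatible with
$|\psi_{j-1}|\lesssim|\psi_{j-1}v|$. Working down from $j=J$, we find
$O(1)$ possible paths. The path and $\omega hx$ determine $x$.

Thus $\cO$ has $\gtrsim NA^{\nu J_1}$ points that satisfy
\eqref{NewHeight}. By \eqref{Parameters}, the result holds with
$R=G^{3C_0+1}$, after decreasing $\eps_0$ if necessary.
\end{proof}

\section{Congruence subgroups and invariable generation}
\label{Results}

\subsection{Existence of a PCS}

\begin{theorem}\label{Main}
Let $n\geq 3$. If a Zariski dense subgroup $H$ of $\slnq$ contains a
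transvection, and an $i$-rotation for each $1\leq i<n$, then $H$
contains a PCS.
\end{theorem}
\begin{proof}
Suppose that the stabilizer of the point $v$ preserves $\ker\ph$. Take
$\eps_0$ from Proposition~\ref{Gain}, and $\gamma$ from
Proposition~\ref{Lines} for $\eps=\eps_0$. Let $0<\eta<1/2$. For
arbitrarily large $T$, the two propositions give
$R\geq T^{\gamma\eps_0}$ such that
\[
T^{\delta-\eta}R^{n+1}\leq\cN(RT^{1+\eta})
\leq(RT^{1+\eta})^{\delta+\eta}.
\]
As $\delta\leq n$, this implies that $R^{1/2}\leq T^{(n+3)\eta}$,
which is false for small $\eta$.

So some $h\in H$ fixes the point $v$ and moves $\ker\ph$. Then $u$ and
$huh^{-1}$ have the same center and different axes, and
Lemma~\ref{TwoTransvections} applies.
\end{proof}

\begin{corollary}\label{Dense}
Let $n\geq 3$. A Zariski dense subgroup $H$ of $\slnq$ that contains a
transvection is either discrete in $\SL(n,\R)$ or contains a PCS.
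\end{corollary}
\begin{proof}
The Lie algebra of the closure of $H$ in $\SL(n,\R)$ is an ideal. So
if $H$ is not discrete then it is dense. A ratio of two eigenvalues of
a rational matrix has degree at most $n^2$ over $\Q$, and there are
finitely many roots of unity of such degree. Hence, for each $i$, some
non-empty open subset of $\SL(n,\R)$ has the property that all its
rational points are $i$-rotations.
\end{proof}

\begin{remark}
Statements of this type are predicted by the Greenberg--Shalom
hypothesis; see \cite{BFMvL}, which also explains the link with
groups generated by two parabolic elements when $n=2$.
\end{remark}

\begin{corollary}\label{FiniteSet}
Let $n\geq 3$. There is a set $\Sigma$ of $n+1$ elements of $\Gamma_n$
such that any subgroup $H$ of $\slnq$ containing a
$\GL(n,\Q)$-conjugate of a positive power of each element of $\Sigma$
contains a PCS.
\end{corollary}
\begin{proof}
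By Dirichlet's unit theorem, a real number field of degree $n$ has a
unit of norm $1$ with exactly one conjugate outside the open unit
disc. Multiplication by this unit gives $g\in\Gamma_n$ all of whose
positive powers are irreducible over $\Q$. Let $\Sigma$ consist of
$g$, $t_{12}(1)$, and $n-1$ rotations as in
Lemma~\ref{RotationsExist}. By Theorem~\ref{Main} it suffices to show
that $H$ is Zariski dense.

The identity component $\mathbf{G}$ of the Zariski closure of $H$ is
defined over $\Q$. It contains a rational conjugate of a positive
power of each element of $\Sigma$. So it is irreducible over $\Q$, and
contains a rational transvection $1+v\ph$. The spans of $\mathbf{G}v$
and $\ph\mathbf{G}$ are defined over $\Q$, so have dimension $n$. An
invariant subspace of $\mathbb{C}^n$ either contains $v$ or lies in
$\ker\ph$. Hence $\mathbf{G}$ is absolutely irreducible. A connected
irreducible subgroup of $\SL(n,\mathbb{C})$ containing a transvection
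is $\SL(n,\mathbb{C})$ or a symplectic group
\cite[Proposition~6.4]{BeukersHeckman}. The latter is impossible,
because the spectrum of a $1$-rotation is not closed under inversion.
\end{proof}

\subsection{Arithmetic groups}

A subgroup of $\slnq$ is \emph{arithmetic} if it is commensurable with
$\Gamma_n$.

\begin{theorem}\label{Arithmetic}
For $n\geq 3$, every arithmetic subgroup of $\slnq$ is invariably
generated. In particular, $\slnz$ is invariably generated.
\end{theorem}
\begin{proof}
Let $\Gamma$ be arithmetic, and let $H\leq\Gamma$ meet all conjugacy
classes of $\Gamma$. Each element of $\Sigma$ has a positive power in
$\Gamma$. By Corollary~\ref{FiniteSet}, $H$ contains a PCS, and so has
finite index in $\Gamma$. Modulo its core, $H$ is a subgroup of a
finite group that meets every conjugacy class. Jordan's theorem gives
$H=\Gamma$.
\end{proof}

\subsection{Extension to $\slnq$}

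\begin{theorem}\label{Rational}
For $n\geq 3$, the group $\slnq$ is invariably generated.
\end{theorem}
\begin{proof}
Let $H$ meet all conjugacy classes of $\slnq$. By
Corollary~\ref{FiniteSet}, $\Gamma_{n,m}\leq H$ for some $m$. Embed
$\slnq$ in $\SL(n,\mathbb{A}_f)$, where $\mathbb{A}_f$ is the ring of
finite adeles. By strong approximation, the closure $K_m$ of
$\Gamma_{n,m}$ is an open subgroup, and $K_m\cap\slnq=\Gamma_{n,m}$.
So the closure $\widehat{H}=HK_m$ of $H$ is open, and
$\widehat{H}\cap\slnq=H$.

Let $p$ be a prime. In some rational basis, $H$ contains
$d=\mathrm{diag}(p,p^{-1},1,\ldots,1)$. The group
$\widehat{H}\cap\SL(n,\Q_p)$ is open in $\SL(n,\Q_p)$ and normalized
by $d$. Conjugating by powers of $d$, we see that it contains
$t_{1j}(\Q_p)$ and $t_{j1}(\Q_p)$ for all $j>1$. These generate
$\SL(n,\Q_p)$. Thus the closed group $\widehat{H}$ contains every
factor $\SL(n,\Q_p)$, so it is all of $\SL(n,\mathbb{A}_f)$. We
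conclude that $H=\slnq$.
\end{proof}

\end{document}
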